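\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem*{conj}{Conjecture}
\newtheorem{letthm}{Theorem}
\renewcommand*{\theletthm}{\Alph{letthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\an}{\mathrm{an}}
\newcommand{\pr}{\mathbf{P}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ms}{\mathscr}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Spec}{Spec}
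\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\title[Equidistribution of preimages for inseparable maps]{Equidistribution of preimages over nonarchimedean fields for inseparable maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the degrees in which Gignac's conjecture on the equidistribution of preimages holds for maps of good reduction. Over a nonarchimedean field of characteristic $p\geq 0$, it holds for every such map whose degree is not a power of $p$. In each remaining degree it fails on the projective plane. For maps of arbitrary reduction, we prove equidistribution whenever the exponent of inseparability is smaller than the degree, and we show that this threshold is sharp.
\end{abstract}

\maketitle

\section{Introduction}

An endomorphism $f$ of a projective variety $X$ is \emph{polarized} of degree $d\geq2$ if $f^*L\cong L^d$ for some ample line bundle $L$. Over the complex numbers, the iterated preimages of a point under such a map equidistribute to a canonical measure, unless the point lies in a proper Zariski closed set $E$ which is \emph{totally invariant}, meaning that $f^{-1}(E)=E$. This is due to Brolin \cite{Bro}, Lyubich \cite{Lyu} and Freire--Lopes--Ma\~n\'e \cite{FLM} in dimension one, and to Briend--Duval \cite{BD} and Dinh--Sibony \cite{DS} in higher dimensions.

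Now let $K$ be an algebraically closed complete nonarchimedean field of characteristic $p\geq 0$, possibly trivially valued, with residue field $k$. The canonical measure of $f$, constructed by Chambert-Loir \cite{CL}, lives on the Berkovich space $X^\an$. Gignac \cite{Gig} proposed the following counterpart of the complex theorem.

\begin{conj}[Gignac]
Let $f$ be a flat polarized endomorphism of degree $d\geq2$ of a projective variety $X$ over $K$, and let $x\in X^\an$. Take the smallest totally invariant closed set whose analytification contains $x$, and let $Y$ be its component with $x\in Y^\an$. If $f^{-n}(Y)=Y$, then the iterated $f^n$-preimages of $x$ equidistribute to the canonical measure $\mu_Y$ of $f^n|_Y$.
\end{conj}

The case $X=\pr^1$ is a theorem of Favre and Rivera-Letelier \cite{FRL}. In higher dimensions, the main theorem of \cite{Gig} treats maps of good reduction under two restrictions. The characteristic of $k$ must not divide $d$, and the \emph{reduction} of $x$ must avoid the proper totally invariant closed sets of the reduced map. The second restriction discards an open neighborhood of the expected exceptional set. For trivially valued $K$, Gignac recovers some of the discarded points, including the tame valuations when $X$ is smooth. Xie \cite{Xie} extended the method of reduction to separable maps of large topological degree. Equidistribution theorems for small points, such as Yuan's \cite{Yuan}, allow bad reduction but need arithmetic hypotheses on $f$ and $x$.

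Our main concern is the case $p\mid d$, in which $f$ may be inseparable. The first result removes the restriction on $x$ and replaces the restriction on $d$ by the optimal one.

\begin{letthm}\label{thmA}
Let $d\geq 2$.
\begin{enumerate}
\item[$1.$] If $d$ is not a power of $p=\mathrm{char}(K)$, then the conjecture holds for every polarized endomorphism of degree $d$ over $K$ with good reduction.
\item[$2.$] If $d$ is a power of $p$, then for every $r\geq2$ the conjecture fails for some endomorphism of $\pr^r_K$ of degree $d$ with good reduction.
\end{enumerate}
\end{letthm}

Over a trivially valued field, every flat polarized map has good reduction. For these fields, then, the conjecture is true in degree $d$ if and only if $d$ is not a power of $p$.

The second result makes no assumption on the reduction. The \emph{exponent} $q(g)$ of a dominant endomorphism $g$ of a variety $Y$ is the least power $q$ of $p$ such that $a^q$ is separable over $g^*K(Y)$ for all $a\in K(Y)$. We write $d_p$ for the largest power of $p$ dividing $d$. When $p=0$ we set $q(g)=d_p=1$.

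\begin{letthm}\label{thmB}
Let $f\colon X\to X$ be flat and polarized of degree $d\geq2$ over $K$, and let $Y\subseteq X$ be an irreducible totally invariant closed set. Suppose that $q(f^n|_Y)<d^n$ for some $n\geq1$. Then
\begin{enumerate}
\item[$1.$] $Y$ has a largest proper totally invariant closed subset $\ms E_Y$;
\item[$2.$] the preimages of $x\in Y^\an$ equidistribute to $\mu_Y$ if and only if $x\notin\ms E_Y^\an$.
\end{enumerate}
In particular, the conjecture holds for every $f$ when $d_p^{\dim X}<d$.
\end{letthm}

The threshold is sharp in two ways. Statement 1 fails for the Frobenius map, which has $q(f^n)=d^n$. Moreover, for every $\varepsilon>0$ there is a counterexample to the conjecture with $q(f|_Y)\leq d^{1+\varepsilon}$; see Remark~\ref{rem:sharp}.

We do not know whether good reduction is needed in the first part of Theorem~\ref{thmA}. Theorem~\ref{thmB} leaves open the maps of bad reduction with large exponents, for instance some maps of degree $6$ on $\pr^2$ in characteristic $3$.

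The proof of Theorem~\ref{thmA} starts with a statement about the Zariski topology.

\begin{letthm}\label{thmC}
Let $f\colon X\to X$ be flat and polarized of degree $d\geq2$ over an algebraically closed field, and assume that $d$ is not a power of the characteristic. Then $f$ has finitely many totally invariant closed sets. If the smallest one containing a point $x\in X$ is irreducible, with generic point $\eta$, then $d^{-n\dim X}f^{n*}\delta_x\to\delta_\eta$ on every constructible set.
\end{letthm}

When the characteristic does not divide $d$, this is \cite[Corollary 4.10 and Theorem 5.1]{Gig}; see also \cite[Proposition 3.6]{MZ} and \cite[Theorem 1.22]{Xie}. Gignac's proof compares the sizes of multiplicities, and this comparison breaks down for inseparable maps. We instead choose a prime $\ell\mid d$ other than the characteristic and compare $\ell$-adic valuations of degrees, which inseparability does not affect.

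The same prime drives the proof of Theorem~\ref{thmA}. If the preimages of $x$ do not equidistribute, we construct a totally invariant measure on the valuations centered at a point of the special fiber of some dimension $w<\dim Y$. We show that such a measure forces $\ord_\ell(d^{\dim Y})\leq\ord_\ell(d^{w})$, which is absurd. Theorem~\ref{thmB} is proved differently, by adapting the inverse branches of \cite{Lyu,FLM,BD} to purely inseparable covers of discs.

We fix notation in \S2 and prove Theorem~\ref{thmC} in \S3. The preimages of Shilov points are studied in \S4, and measures on valuations in \S5. These results are combined in \S6 to treat maps of good reduction. In \S7 we prove Theorem~\ref{thmB} and finish the first part of Theorem~\ref{thmA}. The counterexamples are in \S8.

\section{Pull-backs and total invariance}

Varieties are integral schemes. Throughout, $f\colon(X,L)\to(X,L)$ is flat and polarized of degree $d\geq2$. It is finite, surjective and open, of topological degree $D=d^{\dim X}$. For $z\in X$, let $\dim z$ and $\deg z$ be the dimension and the $L$-degree of the closure of $z$. The projection formula reads
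\begin{equation}\label{eq:proj}
[\kappa(z):\kappa(f(z))]\,\deg f(z)=d^{\dim z}\deg z.
\end{equation}
We call $z$, or its closure, \emph{totally periodic} if $f^{-n}(z)=\{z\}$ for some $n\geq 1$. Since $f$ is open, taking preimages commutes with taking closures. Hence a subvariety is totally periodic exactly when it is totally invariant under an iterate, and the closure of a totally invariant set is totally invariant.

Each point $y$ of $X$ or of $X^\an$ has an integer multiplicity $m_f(y)\geq1$, and these add up to $D$ on every fiber \cite[\S2, \S6]{Gig}. The averaging operator
\[
\Lambda\varphi(x)=D^{-1}\sum_{f(y)=x}m_f(y)\varphi(y)
\]
preserves $C^0(X^\an)$. Its adjoint is the normalized pull-back $\Lambda^*=D^{-1}f^*$ on Radon measures. We write $\pi\colon X^\an\to X$ for the map sending a seminorm to its kernel.

\begin{lem}\label{lem:image}
Let $\nu,\nu'$ be Radon probability measures on $X^\an$ with $\nu=\Lambda^*\nu'$. Then $f_*\nu=\nu'$, and for every Borel set $S$ the outer $\nu'$-measure of $f(S)$ is at most $D\nu(S)$.
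\end{lem}

\begin{proof}
The first claim holds because $\Lambda(\varphi\circ f)=\varphi$. If $O$ is open, then $\chi_O$ is the supremum of a directed family of continuous functions. Therefore $\Lambda\chi_O$ is lower semicontinuous and $\nu(O)=\int\Lambda\chi_O\,d\nu'$. On the open set $f(O)=\{\Lambda\chi_O>0\}$ we have $\Lambda\chi_O\geq1/D$. So $\nu'(f(O))\leq D\nu(O)$, and we conclude by outer regularity.
\end{proof}

From now on, $Y\subseteq X$ is an irreducible totally invariant closed set of dimension $r$. We assume $r\geq 1$, since there is nothing to prove for a point. Let $s$ be the separable degree of $f|_Y$. For each $n$, over a dense open subset of $Y$, the geometric fibers of $f^n$ consist of $s^n$ points of equal multiplicity \cite[\S2]{Gig}.

\begin{Def}
A point $x\in Y^\an$ is \emph{nonexceptional} if $\pi(x)$ lies in no totally periodic subvariety $Z\subsetneq Y$. It is a \emph{Shilov point} if the residue field of the valued field $\ms H(x)$ has transcendence degree $r$ over $k$.
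\end{Def}

A Shilov point is an absolute value on $K(Y)$, and its preimages are Shilov points. We recall the construction of $\mu_Y$ from \cite{CL} and \cite[\S3]{Gub}. An ample model of a power of $L|_Y$ determines a probability measure $\mu_0$ carried by finitely many Shilov points, which reduce to generic points of the special fiber. Then $\mu_Y=\lim(\Lambda^*)^n\mu_0$. If $K$ is trivially valued, $\mu_Y$ is the Dirac mass at the trivial absolute value of $K(Y)$.

In the conjecture, $x$ is nonexceptional in $Y$, because the cycle of a totally periodic $Z\subsetneq Y$ is a totally invariant closed set not containing $Y$. After replacing $f$ by an iterate, the conjecture therefore amounts to the statement that
\begin{equation}\label{eq:goal}
\Lambda^n\varphi(x)\longrightarrow\int\varphi\,d\mu_Y\qquad\text{for all }\varphi\in C^0(Y^\an)\text{ and all nonexceptional }x\in Y^\an.
\end{equation}
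Since $\Lambda^*\mu_Y=\mu_Y$, it is enough to prove \eqref{eq:goal} for some iterate of $f$.

We may also replace $K$ by an algebraically closed complete extension $K'$. Indeed, the projection $Y_{K'}^\an\to Y^\an$ is compatible with $\Lambda$ and with canonical measures. Every periodic subvariety of $X_{K'}$ has a dense set of periodic closed points \cite[Theorem 5.1]{Fak}. These points are $K$-rational, since each iterate of $f$ fixes only finitely many closed points by \eqref{eq:proj}. So periodic subvarieties are defined over $K$, and lifts of nonexceptional points are nonexceptional. In proving \eqref{eq:goal} we may thus assume that $K$ is nontrivially valued and that $x\in Y(K)$.

\section{Equidistribution in the Zariski topology}

In this section $V$ is a projective scheme over an algebraically closed field, and $g\colon V\to V$ is finite, flat, surjective and polarized of degree $d$. We assume that $d$ has a prime factor $\ell$ different from the characteristic, and set $a=\ord_\ell d\geq1$. Formula \eqref{eq:proj} and the remarks following it apply to $g$.

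We use two facts from \cite{GigN}; see also \cite[Theorem 3.1]{Gig}. First, every Borel probability measure $\theta$ on $V$ is uniquely a countable sum $\sum\theta[z]\delta_z$. The coefficient $\theta[z]$ is the infimum of the masses of the nonempty open subsets of $\ol{\{z\}}$, and we call $z$ an \emph{atom} if $\theta[z]>0$. Second, every sequence of probability measures has a subsequence which converges to a probability measure on all constructible sets. Note that if $g_*\theta=\theta$, then the atoms of $\theta$ are periodic by Poincar\'e recurrence, and $\theta[\,\cdot\,]$ is constant on each cycle.

Call $z\in V$ \emph{solitary} if $g^{-1}(g(z))=\{z\}$. A periodic point is totally periodic if and only if all points of its cycle are solitary. Let $\beta(z)$ be the $\ell$-adic valuation of the number of geometric points in the fiber of $g$ over $g(z)$. The function $\beta$ is constructible \cite[9.7.9]{EGA}. If $z$ is solitary, this number of points is the separable degree of $\kappa(z)/\kappa(g(z))$, so \eqref{eq:proj} gives
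\begin{equation}\label{eq:beta}
\beta(z)=a\dim z+\ord_\ell\deg z-\ord_\ell\deg g(z).
\end{equation}

\begin{lem}\label{lem:solitary}
Let $\theta_i$ be probability measures on $V$ whose atoms are solitary and have a fixed dimension $w$. Suppose that $g_*\theta_i-\theta_i\to0$ in total variation, and that $\limsup\int\beta\,d\theta_i\leq aw$. Then some totally periodic point is an atom of infinitely many $\theta_i$.
\end{lem}

\begin{proof}
We may assume that $\theta_i$ converges to a measure $\theta$, which is then invariant. Let $z$ be an atom of $\theta$, with closure $Z$. Each nonempty open subset of $Z$ has positive $\theta_i$-mass for large $i$. Hence the set $S$ of solitary points of dimension $w$ in $Z$ is dense in $Z$. It follows that $\dim z\geq w$ and
\[
g^{-1}(g(Z))=g^{-1}\big(\ol{g(S)}\big)=\ol{g^{-1}(g(S))}=Z.
\]
As $g$ preserves dimensions, $z$ is solitary. This holds for all atoms of $\theta$, so they are totally periodic. Summing \eqref{eq:beta} over their cycles gives
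\[
a\sum_z\theta[z]\dim z=\int\beta\,d\theta\leq aw.
\]
Thus every atom $z$ has dimension $w$, and $\theta_i[z]=\theta_i(Z)>0$ for large $i$.
\end{proof}

\begin{prop}\label{prop:finite}
There are finitely many totally periodic points in $V$. If $g^j(z)$ is solitary for all large $j$, then $z$ is one of them.
\end{prop}

\begin{proof}
If there were infinitely many, we could find infinitely many distinct totally periodic cycles of one dimension $w$. By \eqref{eq:beta}, the uniform measures $\theta_i$ on these cycles satisfy $\int\beta\,d\theta_i=aw$. The cycles are disjoint, contrary to Lemma~\ref{lem:solitary}.

For the second claim, suppose that $z'=g^J(z)$ and all its forward images are solitary. Put $\theta_i=i^{-1}\sum_{j<i}\delta_{g^j(z')}$. Formula \eqref{eq:beta} telescopes to give $\int\beta\,d\theta_i\leq a\dim z'+i^{-1}\ord_\ell\deg z'$. By Lemma~\ref{lem:solitary}, some forward image of $z$ is totally periodic. Its cycle is totally invariant, so it contains $z$.
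\end{proof}

\begin{cor}\label{cor:chain}
Let $\theta_0,\theta_1,\dots$ be probability measures on $V$ with $g_*\theta_j=\theta_{j+1}$. Suppose there is $C>0$ such that $\theta_{j+1}(g(S))\leq C\theta_j(S)$ for all $j$ and all constructible $S$. Then every atom of every $\theta_j$ is totally periodic.
\end{cor}

\begin{proof}
The hypothesis gives $\theta_{j+1}[g(y)]\leq C\theta_j[y]$ for all $y\in V$. It suffices to treat an atom $z$ of $\theta_0$. The numbers $c_j=\theta_j[g^j(z)]$ are nondecreasing and at most $1$. If $g^j(z)$ is not solitary, then $g^{j+1}(z)$ has a second preimage, so $c_{j+1}\geq c_j+c_{j+1}/C\geq c_j+c_0/C$. This happens only finitely often, and Proposition~\ref{prop:finite} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $G$ be the set of generic points of a totally invariant closed set. Since $f$ is finite, $f^{-1}(G)\subseteq G$. Since $G$ is finite and $f$ is surjective, $f^{-1}(G)=G$ and $f$ permutes $G$. So the points of $G$ are totally periodic, and finiteness follows from Proposition~\ref{prop:finite}.

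Any sequence of integers tending to infinity has a subsequence $n_i$ such that the limit $\theta_j=\lim_i(\Lambda^*)^{n_i-j}\delta_x$ exists for every $j\geq0$. The pull-back is continuous \cite[Proposition 3.2]{Gig}, so $\theta_j=\Lambda^*\theta_{j+1}$. Corollary~\ref{cor:chain}, with $C=D$, shows that the atoms of $\theta_0$ are totally periodic. They lie in $\ol{\{\eta\}}$. A totally periodic proper subvariety of $\ol{\{\eta\}}$ contains no iterated preimage of $x$, so it has $\theta_0$-mass zero. Hence $\theta_0=\delta_\eta$.
\end{proof}

\section{Preimages of Shilov points}

In this section $K$ is nontrivially valued. We replace $L$ by a very ample power and embed $Y$ in $\pr^N$. An \emph{elementary function of degree $e$} is a function
\[
\varphi=\log\frac{\max_i|P_i|}{\max_j|Q_j|},
\]
where the $P_i$ and $Q_j$ are finitely many forms of degree $e$, none vanishing identically on $Y$. It is \emph{regular} if neither family has a common zero on $Y$. Regular elementary functions are continuous, and they span a dense subspace of $C^0(Y^\an)$ by the lattice form of the Stone--Weierstrass theorem.

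We will estimate $\Lambda^n\varphi$ along curves. Let $K'/K$ be an algebraically closed complete extension with $|K'^\times|=\R_{>0}$, and let $\Gamma$ be a smooth connected projective curve over $K'$. We call a morphism $\gamma\colon\Gamma\to Y_{K'}$ a \emph{dominant curve} if the generic point of $\Gamma$ lies over the generic point of $Y$. We set $\deg\gamma=\deg\gamma^*L$, and also write $\gamma$ for the induced map $\Gamma^\an\to Y^\an$. Let $\rho$ be the path metric on the type 2 points of $\Gamma^\an$.

\begin{lem}\label{lem:curve}
Let $S$ be a nonempty finite set of Shilov points. There are a dense open set $U_0\subseteq Y$ and a constant $C_0$ with the following property. Each $x\in U_0(K)$ lies in the image of a dominant curve $\gamma\colon\Gamma\to Y_{K'}$ such that $\deg\gamma\leq C_0$ and every point of $S$ is the image of a type 2 point of $\Gamma^\an$.
\end{lem}

\begin{proof}
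By weak approximation, there are $t_1,\dots,t_r\in K(Y)$ such that every point of $S$ restricts to the Gauss norm on $K[t_1,\dots,t_r]$. Let $Y'$ be the graph of the rational map $t=[1:t_1:\dots:t_r]$. The projection $\tau\colon Y'\to\pr^r$ is surjective and generically finite. By Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jou}, $\tau^{-1}(l)$ is a geometrically irreducible curve for all lines $l$ in a dense open subset $\mc G$ of the Grassmannian. After shrinking $\mc G$, these curves form a flat family, so their $L$-degrees are bounded by a constant $C_0$. Choose $U_0$ so that $t$ is defined on $U_0$ and each point of $t(U_0)$ lies on a line of $\mc G$.

Let $b\in K^{r+1}$ be a vector of norm $1$ representing $t(x)$. Choose $K'$ containing elements $\xi_0,\dots,\xi_r$ of norm $1$ whose residues are algebraically independent over $k$. The line $l$ parametrized by $z\mapsto[\xi+zb]$ is the generic line through $t(x)$, so it lies in $\mc G(K')$. Let $\Gamma$ be the normalization of $\tau^{-1}(l)_{\mathrm{red}}$. The Gauss point of $l$ lies over the Gauss point of $\pr^{r,\an}_K$, and so does each $\zeta\in S$. Two valued extensions of a valued field embed in a common one. Hence $\zeta$ is the image of a point of $\Gamma^\an$ above the Gauss point of $l$. This point has type 2, and its existence shows that the curve is dominant.
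\end{proof}

Let $\gamma$ be a dominant curve and let $n\geq0$. The algebra $K'(\Gamma)\otimes_{K(Y),f^{n*}}K(Y)$ is a product of local Artinian rings. Let $l_\alpha$ be their lengths. Their residue fields are the function fields of smooth projective curves $\Gamma_\alpha$. These come with finite maps $g_\alpha\colon\Gamma_\alpha\to\Gamma$ and define dominant curves $\gamma_\alpha\colon\Gamma_\alpha\to Y_{K'}$ with $f^n\circ\gamma_\alpha=\gamma\circ g_\alpha$. We have
\begin{equation}\label{eq:lift}
\sum_\alpha l_\alpha\deg g_\alpha=d^{nr},\qquad \deg\gamma_\alpha=d^{-n}\deg g_\alpha\deg\gamma.
\end{equation}

\begin{lem}\label{lem:lip}
Let $\varphi$ be elementary of degree $e$, and let $\zeta,\zeta'\in\Gamma^\an$ have type 2. Then
\[
|\Lambda^n\varphi(\gamma(\zeta))-\Lambda^n\varphi(\gamma(\zeta'))|\leq e\,d^{-n}\deg\gamma\cdot\rho(\zeta,\zeta').
\]
\end{lem}

\begin{proof}
Since $k$ is infinite, there are linear combinations $P$ of the $P_i$ and $Q$ of the $Q_j$ such that $\varphi=\log|P/Q|$ at the finitely many $f^n$-preimages of $\gamma(\zeta)$ and $\gamma(\zeta')$. Let $H\in K'(\Gamma)$ be the pull-back of the norm of $P/Q$ under $f^n|_Y$. At $\zeta$ and $\zeta'$ we have $\Lambda^n\varphi\circ\gamma=d^{-nr}\log|H|$. Moreover $H=\prod_\alpha N_{g_\alpha}(\gamma_\alpha^*(P/Q))^{l_\alpha}$, so \eqref{eq:lift} gives
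\[
\deg H\leq\sum_\alpha l_\alpha e\deg\gamma_\alpha=e\,d^{n(r-1)}\deg\gamma.
\]
By the slope formula \cite[Theorem 5.15]{BPR}, the slopes of $\log|H|$ are at most $\deg H$ in absolute value. The estimate follows.
\end{proof}

\begin{prop}\label{prop:shilov}
Let $\zeta$ be a Shilov point. The sequence $\Lambda^n\varphi(\zeta)$ is bounded if $\varphi$ is elementary, and it converges to $\int\varphi\,d\mu_Y$ if $\varphi\in C^0(Y^\an)$. Moreover, $\mu_Y(Z^\an)=0$ for every closed $Z\subsetneq Y$.
\end{prop}

\begin{proof}
Let $\varphi$ be elementary. The two lemmas give $\Lambda^n\varphi(\zeta)-\Lambda^n\varphi(\zeta')=O(d^{-n})$ for each Shilov point $\zeta'$. Averaging over $\zeta'\in f^{-1}(\zeta)$ gives $\Lambda^n\varphi(\zeta)-\Lambda^{n+1}\varphi(\zeta)=O(d^{-n})$, so the sequence converges. If $\varphi$ is regular, averaging over $\zeta'$ with respect to $\mu_0$ identifies the limit with $\int\varphi\,d\mu_Y$. The case of continuous $\varphi$ follows by density.

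Finally, take a form $Q$ of degree $e$ that vanishes on $Z$ but not on $Y$. Let $X_i$ be the homogeneous coordinates, and put $u=\log(\max_i\{|Q|,|X_i|^e\}/|Q|)\geq0$. For every $M>0$ we have $M\mu_Y(Z^\an)\leq\int\min(u,M)\,d\mu_Y\leq\sup_n\Lambda^nu(\zeta)$. The right side is finite and independent of $M$.
\end{proof}

\section{Totally invariant measures on valuations}

This section is local and does not involve $K$. Let $(A,\mf m,\kappa)$ be a countable Noetherian local domain with $\mf m\neq0$, and let $M$ be its fraction field. Let $\sigma\colon A\to A$ be an injective local endomorphism such that $[M:\sigma M]$ and $[\kappa:\sigma\kappa]$ are finite.

The set $\mc V$ of valuations $v\colon M^\times\to\R$ is a Polish space under pointwise convergence. The map $Tv=v\circ\sigma$ is continuous and finite-to-one, so it sends Borel sets to Borel sets. We say that $v$ is \emph{centered} if $v\geq0$ on $A$ and $v>0$ on $\mf m$.

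\begin{thm}\label{thm:local}
Suppose that $\mc V$ carries a $T$-invariant Borel probability measure for which almost every valuation is centered and $T$ maps null sets to null sets. Then
\[
\ord_\ell[M:\sigma M]\leq\ord_\ell[\kappa:\sigma\kappa]\qquad\text{for every prime }\ell\neq\mathrm{char}(\kappa).
\]
\end{thm}

Step 1 below encodes a valuation by ideals in a Noetherian ring. Favre, Truong and Xie \cite{FTX} used this idea to show that maps of good reduction have zero entropy. The other steps deal with the residue field $k(v)$ of $v$, which need not be finitely generated over $\kappa$.

\begin{proof}
We will repeatedly use the following observation. If a real Borel function $\psi$ satisfies $\psi\circ T\geq\psi$ almost everywhere, then $\psi\circ T=\psi$ almost everywhere, as one sees by integrating $\arctan\psi$.

\smallskip
\emph{Step 1: passage to residue fields.} Let $v$ be centered. As $\mf m$ is finitely generated, each ideal $\{a\in A:v(a)\geq t\}$ contains a power of $\mf m$ and so has finite colength. Hence the semigroup $\Sigma(v)=v(A\smallsetminus0)$ is a sequence $0=t_0(v)<t_1(v)<\cdots$ tending to infinity. The valuation $v$ is determined by this sequence and the ideals $J_i(v)=\{a\in A:v(a)\geq t_i(v)\}$.

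Since $\Sigma(Tv)\subseteq\Sigma(v)$, we have $t_i(Tv)\geq t_i(v)$. Thus, almost everywhere, $\Sigma(Tv)=\Sigma(v)$ and $J_i(Tv)=\sigma^{-1}J_i(v)$. The ring $A$ has countably many ideals, and the law of $J_i$ is invariant under $J\mapsto\sigma^{-1}J$. So $J_i(v)$ is almost surely periodic under this map.

Let $G$ be the set of centered $v$ such that $\Sigma(Tv)=\Sigma(v)$ and all $J_i(v)$ are periodic. It has full measure. Any map is injective on its periodic points, so $T$ is injective on $G$. The set $T(\mc V\smallsetminus G)$ is null by hypothesis. Therefore $T^{-1}(Tv)=\{v\}$ for almost every $v$; that is, $v$ is the only extension of $v|_{\sigma M}$ to $M$. The ramification index is $1$ because $\Sigma(Tv)=\Sigma(v)$.

Ostrowski's lemma \cite{Kuh} says that when a valuation extends uniquely to a finite extension, the degree is the product of the ramification index, the residue degree and a power of the residue characteristic. (The last factor is $1$ in residue characteristic zero.) Writing $\sigma$ also for the induced embedding $k(Tv)\to k(v)$, we obtain
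\begin{equation}\label{eq:ostr}
\ord_\ell[k(v):\sigma k(Tv)]=\ord_\ell[M:\sigma M]\qquad\text{almost everywhere.}
\end{equation}

\smallskip
\emph{Step 2: finitely generated subfields.} For $N\geq1$, choose $b\in A$ with $v(b)=t_1(v)+\dots+t_N(v)$. The residues of the quotients $a/b$, where $a\in A$ and $v(a)\geq v(b)$, form a finite dimensional $\kappa$-vector space $E_N(v)\subseteq k(v)$ containing $1$. Changing $b$ multiplies this space by a nonzero element of $k(v)$, and does not change the field $k_N(v)$ that it generates. Multiplying numerators and denominators by suitable elements of $A$ shows that the fields $k_N(v)$ increase with $N$ and exhaust $k(v)$.

Let $\ol\kappa$ be the algebraic closure of $\kappa$ in an algebraic closure of $k(v)$. The $\ol\kappa$-span of $E_N(v)$, viewed as a linear system, defines an embedded projective variety $Z_N(v)$ over $\ol\kappa$ with function field $\ol\kappa k_N(v)$. All numerical invariants used below are Borel functions of $v$. Indeed, they are determined by finitely many elements of $A$ and by ideals of relations in polynomial rings over $\kappa$. These data range over a countable set, and each relation is a Borel condition on $v$.

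Suppose that $\Sigma(Tv)=\Sigma(v)$. Choose a denominator $b'$ for $Tv$, and take $b=\sigma b'$ for $v$. Then $\sigma E_N(Tv)\subseteq E_N(v)$. So a linear projection maps $Z_N(v)$ dominantly to a variety $Z'$ with function field $\ol\kappa\,\sigma k_N(Tv)$. As $\ol\kappa$ is also an algebraic closure of $\sigma\kappa$, the variety $Z'$ has the same dimension and degree as $Z_N(Tv)$. In particular $\dim Z_N(Tv)\leq\dim Z_N(v)$, and equality holds almost everywhere. The projection is then generically finite, so
\[
[\ol\kappa k_N(v):\ol\kappa\,\sigma k_N(Tv)]\cdot\deg Z_N(Tv)\leq\deg Z_N(v).
\]
Applying the observation to $\deg Z_N$, we conclude that
\begin{equation}\label{eq:geom}
\ol\kappa k_N(v)=\ol\kappa\,\sigma k_N(Tv)\qquad\text{almost everywhere.}
\end{equation}

\smallskip
\emph{Step 3: degrees at level $N$.} Let $\kappa_N(v)$ be the separable closure of $\kappa$ in $k_N(v)$. It is finite over $\kappa$, and we put $c_N(v)=\ord_\ell[\kappa_N(v):\kappa]$. For $v$ satisfying \eqref{eq:geom}, write
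\[
k'=\sigma k_N(Tv)\subseteq k''=k_N(v),\qquad\kappa'=\sigma\kappa_N(Tv)\subseteq\kappa''=\kappa_N(v).
\]
There is a finite extension $\lambda/\kappa''$ with $\lambda k'=\lambda k''$. Since $\kappa'$ is separably closed in $k'$, the separable degrees satisfy $[\lambda k':k']_s=[\lambda:\kappa']_s$. Likewise $[\lambda k'':k'']_s=[\lambda:\kappa'']_s$. Dividing gives $[k'':k']_s=[\kappa'':\kappa']_s$. As $\ell\neq\mathrm{char}(\kappa)$, we get
\[
\beta_N(v):=\ord_\ell[k_N(v):\sigma k_N(Tv)]=\ord_\ell[\kappa:\sigma\kappa]+c_N(v)-c_N(Tv).
\]
Since $\beta_N\geq0$, the functions $\min(c_N,n)-\min(c_N\circ T,n)$ are bounded below by $-\ord_\ell[\kappa:\sigma\kappa]$. They have integral zero. Letting $n\to\infty$, Fatou's lemma gives
\begin{equation}\label{eq:mean}
\int\beta_N\leq\ord_\ell[\kappa:\sigma\kappa].
\end{equation}

\smallskip
\emph{Step 4: the limit $N\to\infty$.} Fix a basis of $k(v)$ over $\sigma k(Tv)$ that contains $1$. For large $N$, this basis lies in $k_N(v)$ and its structure constants lie in $\sigma k_N(Tv)$. Its span over $\sigma k_N(Tv)$ is then a subfield of $k_N(v)$. Hence $[k(v):\sigma k(Tv)]$ divides $[k_N(v):\sigma k_N(Tv)]$. By \eqref{eq:ostr}, we have $\liminf_N\beta_N\geq\ord_\ell[M:\sigma M]$ almost everywhere. The theorem follows from \eqref{eq:mean} and Fatou's lemma.
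\end{proof}

\section{Equidistribution for maps of good reduction}

Let $K^\circ$ be the valuation ring of $K$, with maximal ideal $\mf m_K$. Assume that $f$ has \emph{good reduction} in the sense of \cite[\S\S7--8]{Gig}. Thus $f$ extends to a finite flat polarized endomorphism $F$ of a flat projective $K^\circ$-model $\mc X$ of $X$ with irreducible special fiber $\mc X_k$.

The reduction map $\red\colon X^\an\to\mc X_k$ pulls open sets back to closed sets, and $\red\circ f=F_k\circ\red$. If $F_k(\xi)=\red(y)$, then $\xi$ is the reduction of a preimage of $y$ \cite[Proposition 7.3]{Gig}. The same lifting property holds for $\pi$, since absolute values extend to finite extensions. Each set $\red^{-1}(\xi)$ is a filtered intersection of relatively closed subsets of the open set $\red^{-1}(\ol{\{\xi\}})$. It is therefore Borel, and its mass for a Radon probability measure $\nu$ is $(\red_*\nu)[\xi]$.

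\begin{lem}\label{lem:dist}
Let $E\subseteq X$ and $W\subseteq\mc X_k$ be closed sets with $f(E)\subseteq E$ and $F_k(W)\subseteq W$. There are continuous functions $h_E,h_W\colon X^\an\to[0,1]$ such that
\[
h_E\circ f\leq h_E,\quad\{h_E=0\}=E^\an,\qquad h_W\circ f\leq h_W,\quad\{h_W<1\}=\red^{-1}(W).
\]
\end{lem}

\begin{proof}
For an ideal sheaf $\mc I$ of finite type on $\mc X$, put $|\mc I|(y)=\max|a_i(y)|$, where the $a_i$ generate $\mc I$ at $\red(y)$. This function is continuous. If $F^*\mc I\subseteq\mc I$, then $|\mc I|\circ f\leq|\mc I|$.

For $E$, take the ideal of its reduced closure in $\mc X$. This closure is flat over $K^\circ$, hence finitely presented \cite[I, Corollaire 3.4.7]{RG}, so the ideal has finite type. The ideal of the reduced scheme $W$ is stable under $F^*$, and it has the form $\mc J+\mf m_K\mc O_{\mc X}$ with $\mc J$ of finite type. Therefore $F^*\mc J\subseteq\mc J+\varpi\mc O_{\mc X}$ for some $\varpi\in\mf m_K$. For $W$, take $\mc I=\mc J+\varpi\mc O_{\mc X}$.
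\end{proof}

For the rest of the section, $K$ is nontrivially valued and $\ell\neq\mathrm{char}(k)$ is a prime dividing $d$. Then \S3 applies both to $f$ and to $F_k$. Suppose that $\nu_0,\nu_1,\dots$ are Radon probability measures with $\nu_j=\Lambda^*\nu_{j+1}$. By Lemma~\ref{lem:image} and the lifting properties, their images under $\pi$ and under $\red$ satisfy the hypotheses of Corollary~\ref{cor:chain}. Thus
\begin{equation}\label{eq:atoms}
\text{all atoms of }\pi_*\nu_j\text{ and of }\red_*\nu_j\text{ are totally periodic.}
\end{equation}

\begin{prop}\label{prop:rigid}
Let $\nu$ be a Radon probability measure on $Y^\an$ such that $\Lambda^*\nu=\nu$ and $\nu(Z^\an)=0$ for every closed $Z\subsetneq Y$. Then every atom of $\red_*\nu$ has dimension at least $r$.
\end{prop}

\begin{proof}
Let $\xi$ be an atom, of dimension $w$. It is totally periodic by \eqref{eq:atoms}, so after replacing $f$ by an iterate we may assume that $F_k^{-1}(\xi)=\{\xi\}$. Let $\mc Y$ be the reduced closure of $Y$ in $\mc X$. Then $\sigma=F^*$ is an injective local endomorphism of $\mc O_{\mc Y,\xi}$. By \eqref{eq:proj}, it has degree $d^r$ on the fraction field and degree $d^w$ on the residue field.

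We first descend to a Noetherian ring. Let $K^\circ[y_1,\dots,y_n]$ be the coordinate ring of an affine neighborhood of $\xi$ in $\mc Y$. Write $\sigma y_i=P_i(y)/Q_i(y)$, where $P_i,Q_i$ are polynomials over $K^\circ$ and $Q_i(y)$ is a unit at $\xi$. Choose a finitely generated subring $R\subseteq K^\circ$ containing their coefficients and a nonzero element of $\mf m_K$. Let $K_0=\Frac R$, and let $k_0$ be the fraction field of the image of $R$ in $k$. After enlarging $R$, we may assume that the ideal of relations of the $y_i$ over $K$ is defined over $K_0$, and that the ideal of relations of the $y_i(\xi)$ over $k$ is defined over $k_0$.

Let $(A,\mf m,\kappa)$ be the localization of $R[y_1,\dots,y_n]$ at the prime induced by $\xi$, and let $M=\Frac A$. This ring is countable, Noetherian and stable under $\sigma$. The rings $K\otimes_{K_0}M$ and $k\otimes_{k_0}\kappa$ are domains, with fraction fields $K(Y)$ and $\kappa(\xi)$. Hence
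\[
[M:\sigma M]=d^r,\qquad[\kappa:\sigma\kappa]=d^w.
\]

Let $Y^\circ$ be the set of points of $Y^\an\cap\red^{-1}(\xi)$ at which no nonzero element of $A$ vanishes. Only countably many null sets have been removed, so $\nu(Y^\circ)>0$. The restriction of $\nu$ to $Y^\circ$ is $f$-invariant. Each $z\in Y^\circ$ defines a centered valuation $\res(z)\colon a\mapsto-\log|a(z)|$ on $M$, and $\res\circ f=T\circ\res$. After normalizing and pushing forward, we obtain a $T$-invariant probability measure on $\mc V$.

It remains to check the condition on null sets. Suppose that $z\in Y^\circ$ and $v\in\mc V$ satisfy $Tv=\res(z)$. There are a valued extension $\Omega$ of $\ms H(z)$ and an embedding $\iota\colon M\to\Omega$ inducing $v$, such that $\iota\circ\sigma$ is evaluation at $z$. The ring $K\otimes_{K_0}M$ is a localization of the coordinate ring $K[y_1,\dots,y_n]$, and $f^*$ acts on it as $\mathrm{id}\otimes\sigma$. So $\mathrm{id}\otimes\iota$ defines a point $z'\in Y^\an$ with $f(z')=z$. Since $F_k^{-1}(\xi)=\{\xi\}$, we have $z'\in Y^\circ$, and $\res(z')=v$. This proves that
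\[
\res^{-1}(T\mc N)\subseteq f(\res^{-1}\mc N)\qquad\text{for every }\mc N\subseteq\mc V.
\]
By Lemma~\ref{lem:image}, $T$ maps null sets to null sets. Theorem~\ref{thm:local} now gives $r\ord_\ell d\leq w\ord_\ell d$.
\end{proof}

\begin{thm}\label{thm:good}
Suppose that $f$ has good reduction and that $d$ is not a power of $\mathrm{char}(k)$. Then \eqref{eq:goal} holds.
\end{thm}

\begin{proof}
We may assume that $K$ is nontrivially valued. Let $x\in Y^\an$ be nonexceptional. Fix a nonprincipal ultrafilter on the positive integers, and for $j\geq0$ let $\nu_j$ be the limit of $(\Lambda^*)^{n-j}\delta_x$ along it. Then $\nu_j=\Lambda^*\nu_{j+1}$. It suffices to prove that $\nu_0=\mu_Y$ for every choice of ultrafilter.

Let $E$ be the union of the totally periodic proper subvarieties of $Y$. It is closed by Proposition~\ref{prop:finite}, and $h_E(x)>0$. All iterated preimages of $x$ lie in the compact set $\mc K=\{y\in Y^\an:h_E(y)\geq h_E(x)\}$. So every $\nu_j$ is carried by $\mc K$.

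We claim that all atoms of all the measures $\red_*\nu_j$ have dimension at least $r$. Suppose that $\red_*\nu_i$ has an atom of smaller dimension. This atom is periodic by \eqref{eq:atoms}; let $W$ be the closure of its cycle. For some $c<1$, the compact set $\{h_W\leq c\}$ has $\nu_i$-mass $\varepsilon>0$. It is mapped into itself by $f$, so it has $\nu_j$-mass at least $\varepsilon$ for all $j\geq i$.

Let $\nu$ be a cluster point of the averages $n^{-1}\sum_{j<n}\nu_j$. Then $\Lambda^*\nu=\nu$, $\nu(\mc K)=1$ and $\nu(\red^{-1}W)\geq\varepsilon$. The atoms of $\pi_*\nu$ are totally periodic by \eqref{eq:atoms}, and they lie in $Y\smallsetminus E$. So $\pi_*\nu$ is the Dirac mass at the generic point of $Y$, and Proposition~\ref{prop:rigid} applies to $\nu$. But $\red_*\nu$ has an atom in $W$, and $\dim W<r$. This contradiction proves the claim.

Let $\xi\in\mc Y_k$ have dimension at least $r$, and choose $t_1,\dots,t_r\in\mc O_{\mc Y,\xi}$ whose residues are algebraically independent over $k$. Any point of $Y^\an$ reducing to $\xi$ restricts to the Gauss norm on $K[t_1,\dots,t_r]$. It is thus a Shilov point, and there are finitely many such points because $K(Y)$ is finite over $K(t_1,\dots,t_r)$. By the claim, \eqref{eq:atoms} and Proposition~\ref{prop:finite}, all the $\nu_j$ are carried by one finite set of Shilov points. For $\varphi\in C^0(Y^\an)$, Proposition~\ref{prop:shilov} gives
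\[
\int\varphi\,d\nu_0=\int\Lambda^j\varphi\,d\nu_j\longrightarrow\int\varphi\,d\mu_Y\qquad(j\to\infty).\qedhere
\]
\end{proof}

\section{Equidistribution for maps of small exponent}

We now drop the assumption of good reduction. Assume that $K$ is nontrivially valued and that $q=q(f|_Y)<d$. Exponents are submultiplicative, so $q(f^n|_Y)\leq q^n$.

Choose a primitive element for the separable part of $K(Y)/f^*K(Y)$. Spreading it out, we find a dense affine open set $U\subseteq Y$ and a monic polynomial $P\in\mc O(U)[T]$ of degree $s$, with invertible discriminant, such that
\[
\mc O_Y(f^{-1}U)^q\subseteq\mc O(U)[T]/(P)\subseteq\mc O_Y(f^{-1}U).
\]
After shrinking $U$ and replacing $L$ by a power, we may assume that $U=Y\cap\A^N$ in the embedding of \S4. Let $B=Y\smallsetminus U$, and let $y_1,\dots,y_N$ be the affine coordinates. The function $u=\log\max(1,|y_1|,\dots,|y_N|)$ is elementary of degree $1$.

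Fix a Shilov point $\zeta$, and put $C_1=\sup_n\Lambda^nu(\zeta)<\infty$. Let $U_0$ and $C_0$ be given by Lemma~\ref{lem:curve} for $S=\{\zeta\}$. For $J\geq1$, the set $V_J=U_0\smallsetminus\bigcup_{0\leq j<J}f^j(B)$ is open and dense in $Y$.

\begin{prop}\label{prop:branch}
There is a constant $C$ such that, for all $J\geq1$, $x\in V_J(K)$ and $\varphi\in C^0(Y^\an)$,
\[
\limsup_{n\to\infty}\Big|\Lambda^n\varphi(x)-\int\varphi\,d\mu_Y\Big|\leq C(q/d)^J\|\varphi\|.
\]
\end{prop}

To prove this, take the curve $\gamma\colon\Gamma\to Y_{K'}$ through $x$ given by Lemma~\ref{lem:curve}. Choose a closed unit disc in an affine part of $\Gamma^\an$, with coordinate $z$, whose center maps to $x$. For $t\geq0$, let $\D_t=\{|z|\leq e^{-t}\}$ and let $\zeta_t$ be its boundary point. There is a constant $\rho_0$ such that $\zeta_t$ lies within distance $\rho_0+t$ of a type 2 point above $\zeta$.

Let $R_{n,t}$ be the Tate algebra of power series in $z^{1/q^n}$ converging on $\D_t$. Its maximal ideals correspond to the points of $\D_t(K')$. An \emph{$n$-branch} on $\D_t$ is a $K'$-morphism $h\colon\Spec R_{n,t}\to Y_{K'}$ with $f^n\circ h=\gamma$. It is \emph{$M$-bounded} if it avoids $B$ and $\|y_i\circ h\|\leq e^M$ for all $i$. For all but finitely many $a\in\D_t(K')$, distinct $n$-branches take distinct values at $a$, and each value has weight $s^{-n}$ in the average defining $\Lambda^n$.

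\begin{lem}\label{lem:branch}
There is a constant $C_2$, depending only on $U\subseteq\A^N$ and $P$, such that the following hold for all $n\geq0$, $t\geq0$ and $M\geq1$.
\begin{enumerate}
\item[$1.$] At most $C_0(q/d)^ns^n$ of the $n$-branches on $\D_t$ meet $B$.
\item[$2.$] At most $M^{-1}\big(C_1+C_0d^{-n}(\rho_0+t)\big)s^n$ of the others fail to be $M$-bounded.
\item[$3.$] Let $h$ be an $M$-bounded $n$-branch on $\D_t$, and put $t'=t+C_2q^nM$. On $\D_{t'}$ we have $|y_i\circ h-y_i(h(0))|\leq e^{-M}$, and there are $s$ distinct $(n+1)$-branches $h'$ with $f\circ h'=h$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We use the curves $\Gamma_\alpha$ of \eqref{eq:lift}. An $n$-branch $h$ induces a $K'(\Gamma)$-embedding of some $K'(\Gamma_\alpha)$ into $\Frac R_{n,t}$, and is determined by it. Suppose that $h(a)\in B$. The place of $\Frac R_{n,t}$ at $a$ restricts to a point $b\in\Gamma_\alpha$ above $a$ with $\gamma_\alpha(b)\in B$. The completion of $\Frac R_{n,t}$ at $a$ is purely inseparable over the completion of $K'(\Gamma)$ at $a$. Hence at most one embedding gives rise to $b$. Since $B$ is a hyperplane section, the number of branches meeting $B$ is at most
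\[
\sum_\alpha\deg\gamma_\alpha\leq C_0d^{-n}\sum_\alpha\deg g_\alpha.
\]
The separable degrees of the $g_\alpha$ add up to $s^n$. For a finite map of smooth curves over $K'$, the inseparable degree equals the exponent, which here is at most $q^n$. So $\sum_\alpha\deg g_\alpha\leq q^ns^n$.

(2) Put $u_M=\min(u,M)$, which is continuous on $Y^\an$. For all but finitely many $a\in\D_t(K')$, we have $\Lambda^nu_M(\gamma(a))\geq s^{-n}\sum_hu_M(h(a))$, where $h$ runs over the branches avoiding $B$. Let $a$ tend to $\zeta_t$. Each branch that is not $M$-bounded contributes $M$ to the limiting sum. On the other hand, Lemma~\ref{lem:lip} gives
\[
\Lambda^nu_M(\gamma(\zeta_t))\leq\Lambda^nu(\gamma(\zeta_t))\leq C_1+C_0d^{-n}(\rho_0+t).
\]

(3) For each $g\in\mc O(U)$ there is a constant $c$, depending only on $g$, such that $\|g\circ h\|\leq e^{cM}$ on $\D_t$. Passing to $\D_{t'}$ multiplies the radius in the variable $z^{1/q^n}$ by $e^{-C_2M}$. Therefore
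\[
|g\circ h-g(h(0))|\leq e^{(c-C_2)M}\quad\text{on }\D_{t'}.
\]
Apply these bounds to the $y_i$, to the coefficients of $P$, and to the inverse of its discriminant. For large $C_2$ we get the first assertion. We also see that the $s$ roots $\theta$ of the specialized polynomial $P_{h(0)}$ satisfy $|\theta|\leq e^{c'M}$ and $|P'_{h(0)}(\theta)|\geq e^{-c'M}$, for a fixed constant $c'$. If $C_2$ is large in terms of $c,c'$ and $s$, Hensel's lemma lifts each $\theta$ to a root of $h^*P$ in $R_{n,t'}$. Each such root extends $h^*$ to a homomorphism $\chi\colon\mc O(U)[T]/(P)\to R_{n,t'}$. The formula $g\mapsto\chi(g^q)^{1/q}$ extends it further to $\mc O_Y(f^{-1}U)\to R_{n+1,t'}$, and this defines $h'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:branch}]
If $n<J$, every $n$-branch satisfies $h(0)\notin B$, because $x\notin f^n(B)$. It is therefore $M$-bounded on a smaller disc, for some $M$. Starting from the $0$-branch $\gamma$ and applying Lemma~\ref{lem:branch}(3) repeatedly, we find $t_J$ such that there are $s^J$ distinct $J$-branches on $\D_{t_J}$.

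Fix $\lambda>1$ with $q\lambda<d$, and let $A\geq1$. For $n\geq J$ put
\[
M_n=A\lambda^n,\qquad t_{n+1}=t_n+C_2q^nM_n.
\]
Then $t_n\leq t_J+C_3A(q\lambda)^n$, where $C_3=C_2/(q\lambda-1)$. Let $b_ns^n$ be the number of $M_n$-bounded $n$-branches on $\D_{t_n}$. Lemma~\ref{lem:branch} gives $b_J\geq1-\varepsilon_J$ and $b_{n+1}\geq b_n-\varepsilon_{n+1}$, where
\[
\varepsilon_n=C_0(1+C_3)(q/d)^n+\frac{C_1+C_0(\rho_0+t_J)}{A\lambda^n}.
\]
Choosing $A$ large, depending on $x$ and $J$, we obtain $1-b_n\leq C_4(q/d)^J$ for all $n\geq J$. The constant $C_4$ does not depend on $x$ or $J$.

By density, we may assume that $\varphi$ is a linear combination of regular elementary functions. By the ultrametric inequality, there is $\eta>0$ such that $\varphi$ takes equal values at any two points of $U(K')$ whose coordinates differ by at most $\eta$. For large $n$, Lemma~\ref{lem:branch}(3) then shows that $\varphi\circ h$ is constant on $\D_{t_{n+1}}(K')$ for each of the $b_ns^n$ branches above. So $\Lambda^n\varphi\circ\gamma$ has oscillation at most $2(1-b_n)\|\varphi\|$ on a cofinite subset of $\D_{t_{n+1}}(K')$, and hence on all of $\D_{t_{n+1}}$ by continuity. In particular,
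\[
|\Lambda^n\varphi(x)-\Lambda^n\varphi(\gamma(\zeta_{t_{n+1}}))|\leq2C_4(q/d)^J\|\varphi\|.
\]
By Lemma~\ref{lem:lip}, we have $\Lambda^n\varphi(\gamma(\zeta_{t_{n+1}}))-\Lambda^n\varphi(\zeta)=O(d^{-n}(\rho_0+t_{n+1}))$. This tends to $0$ because $q\lambda<d$. Proposition~\ref{prop:shilov} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
For statement 1, it suffices to show that the union of the proper totally invariant closed subsets of $Y$ is not dense, since its closure is totally invariant. Both this assertion and \eqref{eq:goal} may be checked after extending $K$ and passing to an iterate. We may therefore work in the setting of this section.

Choose $J$ with $C(q/d)^J<1/2$, and let $Z\subsetneq Y$ be closed and totally invariant. Since $\mu_Y(Z^\an)=0$, there is a continuous $\varphi\colon Y^\an\to[0,1]$ which equals $1$ on $Z^\an$ and satisfies $\int\varphi\,d\mu_Y<1/2$. Then $\Lambda^n\varphi=1$ on $Z^\an$ for all $n$. Proposition~\ref{prop:branch} forces $Z\cap V_J=\varnothing$, which proves statement 1. The same function shows that preimages of points of $Z^\an$ do not equidistribute to $\mu_Y$.

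It remains to prove \eqref{eq:goal} for a nonexceptional $x\in Y(K)$. View $\theta_n=(\Lambda^*)^n\delta_x$ as a measure on the scheme $Y$. We claim that the Ces\`aro means of the $\theta_n$ converge to the Dirac mass at the generic point; compare \cite[Theorem 1.18]{Xie}. Any limit $\theta$ of these means satisfies $\Lambda^*\theta=\theta$. So its atoms are periodic, and every preimage of an atom is an atom. The atoms are therefore totally periodic. Totally periodic proper subvarieties of $Y$ have mass zero for each $\theta_n$, and the claim follows.

In particular, $\sup_i\theta_i(V_J)=1$ for every $J$. Each $\theta_i$ is carried by finitely many $K$-points, and $\Lambda^{n+i}\varphi(x)=\int\Lambda^n\varphi\,d\theta_i$. Hence
\[
\limsup_{n\to\infty}\Big|\Lambda^n\varphi(x)-\int\varphi\,d\mu_Y\Big|\leq\big(C(q/d)^J+2(1-\theta_i(V_J))\big)\|\varphi\|.
\]
Taking the infimum over $i$ and then letting $J\to\infty$ proves statement 2.

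Finally, suppose that $d_p^{\dim X}<d$. If $Y$ is any subvariety with $f^{-n}(Y)=Y$, then $q(f^n|_Y)$ divides the degree $d^{n\dim Y}$ of $f^n|_Y$. So $q(f^n|_Y)\leq d_p^{n\dim X}<d^n$, and the conjecture follows from statement 2 applied to $f^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}, part 1]
If $p>0$, then $\mathrm{char}(k)=p$, and Theorem~\ref{thm:good} applies to every iterate of $f$. If $p=0$, then $d_p=1$, and Theorem~\ref{thmB} applies in every residue characteristic.
\end{proof}

\section{Degrees that are powers of the characteristic}

In this section $d$ is a power of $p=\mathrm{char}(K)>0$, and $r\geq2$. Consider the polynomial map
\[
f(x_1,\dots,x_r)=(x_r^d,\;x_1^d,\;\dots,\;x_{r-2}^d,\;x_{r-1}^d+x_r),
\]
which for $r=2$ is $(x_2^d,\,x_1^d+x_2)$. It extends to an endomorphism of $\pr^r$ of degree $d$ defined over $\F_p$, so it has good reduction over $K$. The open set $\A^r$ is totally invariant. The map is injective on $\A^r(\Omega)$ for every field $\Omega\supseteq K$, and hence it is injective on $\A^{r,\an}$.

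\begin{proof}[Proof of Theorem~\ref{thmA}, part 2]
We first construct an invariant formal curve through the origin. Given $\psi_1,\dots,\psi_{r-1}\in z\F_p[[z]]$, put $\psi_0=z$ and $g=z+\psi_{r-1}^d$. The series $g$ is invertible under composition. The transformation
\[
(\psi_i)_{1\leq i<r}\longmapsto(\psi_{i-1}^d\circ g^{-1})_{1\leq i<r}
\]
sends tuples that agree modulo $z^n$ to tuples that agree modulo $z^{dn}$. It therefore has a fixed point. For this fixed point, $\Psi=(\psi_1,\dots,\psi_{r-1},z)$ satisfies $f\circ\Psi=\Psi\circ g$.

The norm $\|\sum a_nz^n\|=\max|a_n|2^{-n}$ is multiplicative on power series with bounded coefficients in $K$, and substitution of $g$ preserves it. So $P\mapsto\|P\circ\Psi\|$ defines a fixed point $x\in\A^{r,\an}$. By injectivity $f^{-1}(x)=\{x\}$, and thus $(\Lambda^*)^n\delta_x=\delta_x$ for all $n$.

The closure $Y$ of $\pi(x)$ is totally invariant, so it is the variety appearing in the conjecture. No nonzero polynomial in $x_r$ vanishes at $x$, so $\dim Y\geq1$. The canonical metric of $f$ is the standard model metric on $\mc O(1)$. Hence $\mu_Y$ is carried by points whose reductions have dimension $\dim Y$. But $x$ reduces to the origin, so $\delta_x\neq\mu_Y$.
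\end{proof}

\begin{rem}\label{rem:sharp}
These maps also show that $d^n$ cannot be replaced by $d^{n(1+\varepsilon)}$ in Theorem~\ref{thmB}, even if one asks only for the conclusion of the conjecture. Let $\tau$ be the $d$-th power map. Then $f$ is given by a matrix over the commutative ring $\F_p[\tau]$, with characteristic polynomial $T^r-T^{r-1}-\tau^r$. The Cayley--Hamilton theorem gives
\[
(f-\mathrm{id})\circ f^{r-1}=(x_1^{d^r},\dots,x_r^{d^r}).
\]
Restricting to $Y$, we get $q(f^{r-1}|_Y)\leq d^r$. Thus $f^{r-1}$ is a counterexample to the conjecture of degree $d'=d^{r-1}$, whose exponent on $Y$ is at most $(d')^{1+1/(r-1)}$. Here $r$ can be taken arbitrarily large.
\end{rem}

\begin{thebibliography}{FLM83}

\bibitem[BPR13]{BPR} M.~Baker, S.~Payne and J.~Rabinoff, \emph{On the structure of non-Archimedean analytic curves}, Contemp. Math. 605 (2013), 93--121.

\bibitem[BD01]{BD} J.-Y.~Briend and J.~Duval, \emph{Deux caract\'erisations de la mesure d'\'equilibre d'un endomorphisme de $\pr^k(\mathbf C)$}, Publ. Math. IH\'ES 93 (2001), 145--159.

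\bibitem[Bro65]{Bro} H.~Brolin, \emph{Invariant sets under iteration of rational functions}, Ark. Mat. 6 (1965), 103--144.

\bibitem[CL06]{CL} A.~Chambert-Loir, \emph{Mesures et \'equidistribution sur les espaces de Berkovich}, J. Reine Angew. Math. 595 (2006), 215--235.

\bibitem[DS08]{DS} T.-C.~Dinh and N.~Sibony, \emph{Equidistribution towards the Green current for holomorphic maps}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008), 307--336.

\bibitem[Fak03]{Fak} N.~Fakhruddin, \emph{Questions on self maps of algebraic varieties}, J. Ramanujan Math. Soc. 18 (2003), 109--122.

\bibitem[FRL10]{FRL} C.~Favre and J.~Rivera-Letelier, \emph{Th\'eorie ergodique des fractions rationnelles sur un corps ultram\'etrique}, Proc. Lond. Math. Soc. 100 (2010), 116--154.

\bibitem[FTX22]{FTX} C.~Favre, T.~T.~Truong and J.~Xie, \emph{Topological entropy of a rational map over a complete metrized field}, arXiv:2208.00668.

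\bibitem[FLM83]{FLM} A.~Freire, A.~Lopes and R.~Ma\~n\'e, \emph{An invariant measure for rational maps}, Bol. Soc. Brasil. Mat. 14 (1983), 45--62.

\bibitem[Gig14a]{Gig} W.~Gignac, \emph{Equidistribution of preimages over nonarchimedean fields for maps of good reduction}, Ann. Inst. Fourier 64 (2014), 1737--1779; arXiv:1208.5716.

\bibitem[Gig14b]{GigN} W.~Gignac, \emph{Measures and dynamics on Noetherian spaces}, J. Geom. Anal. 24 (2014), 1770--1793.

\bibitem[Gro66]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES 28 (1966).

\bibitem[Gub07]{Gub} W.~Gubler, \emph{Tropical varieties for non-archimedean analytic spaces}, Invent. Math. 169 (2007), 321--376.

\bibitem[Jou83]{Jou} J.-P.~Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Progr. Math. 42, Birkh\"auser, 1983.

\bibitem[Kuh11]{Kuh} F.-V.~Kuhlmann, \emph{The defect}, in Commutative Algebra: Noetherian and Non-Noetherian Perspectives, Springer, 2011, 277--318.

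\bibitem[Lyu83]{Lyu} M.~Lyubich, \emph{Entropy properties of rational endomorphisms of the Riemann sphere}, Ergodic Theory Dynam. Systems 3 (1983), 351--385.

\bibitem[MZ18]{MZ} S.~Meng and D.-Q.~Zhang, \emph{Semi-group structure of all endomorphisms of a projective variety admitting a polarized endomorphism}, arXiv:1806.05828.

\bibitem[RG71]{RG} M.~Raynaud and L.~Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. 13 (1971), 1--89.

\bibitem[Xie21]{Xie} J.~Xie, \emph{Remarks on algebraic dynamics in positive characteristic}, arXiv:2107.03559.

\bibitem[Yua08]{Yuan} X.~Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008), 603--649.

\end{thebibliography}

\end{document}
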